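\documentclass{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\MF}{MF}
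\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Bundles of microlocal categories]{Bundles of microlocal categories and the $K$-theory of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hamiltonian fibration gives rise to a bundle of categories, and Savelyev has proposed that such bundles carry arithmetic information. We confirm this for the fiber $\R^{2n}$, using Tamarkin's sheaf model of the Fukaya category. The Galois group acts on the $p$-adic $K$-theory of the universal bundle through Ihara's power series for Jacobi sums. There are two applications. First, Hamiltonian fibrations over $S^{4k+2}$ produce Soul\'e's cyclotomic elements in $K_{4k+1}(\Z)$, and so generate $K_{>0}(\Z)\otimes\Q$. Away from $2$, fibrations over spheres generate all the odd $K$-groups of $\Z$ if and only if the Kummer--Vandiver conjecture holds. Second, To\"en's secondary $K$-group $K^{(2)}_{2m}(\Z)$ has rank at least the number of partitions of $m$ into odd parts greater than $1$.
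\end{abstract}
\maketitle

\section{Introduction}
Let $M\hookrightarrow P\to X$ be a Hamiltonian fibration with compact monotone fiber. In \cite{S1} Savelyev assembles the Fukaya categories of the fibers into a functor on the simplex category of $X$, a kind of bundle of $A_\infty$ categories. In \cite{S2} he shows that this bundle is non-trivial for non-trivial $S^2$ fibrations over $S^4$. He also sketches how this gives a copy of $\Z$ in degree $4$ of a $2$-periodic variant of To\"en's secondary $K$-theory of $\Z$, and proposes it as a route from symplectic geometry to arithmetic.

Two questions are left open. Do Hamiltonian fibrations give non-zero elements of Quillen's groups $K_*(\Z)$, cf.\ \cite{S3}? And what arithmetic does the categorified $K$-theory of $\Z$ contain? We address both by one computation.

\subsection{Method of sheaves and continuous $K$-theory}
We take the fiber to be $\R^{2n}$. Its symplectomorphism group is homotopy equivalent to $U(n)$, so over $S^{2j}$, $j\ge2$, Hamiltonian fibrations are classified by $\pi_{2j}BSU(n)$. This group is $\Z$ for $n\ge j$.

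In place of the Fukaya category we use Tamarkin's category $\T(\R^n)$ \cite{T1}, with integer coefficients. It is the sheaf counterpart of the action-filtered Fukaya category of $T^*\R^n=\R^{2n}$. Its $K$-theory, in the sense of Efimov, is a shift of $K(\Z)$. In Section \ref{sec:bundle} we associate a bundle of these categories to each fibration with structure group $SU(n)$. Taking $K$-theory fiberwise gives a map
\[
\varepsilon:BSU(n)\to BGL_1K(\Z),
\]
and hence homomorphisms $h_j:\pi_{2j}BSU(n)\to K_{2j-1}(\Z)$.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item Let $j\ge3$ be odd and $n\ge j$. Then $h_j$ is injective. For each odd prime $p$, its image spans the same submodule of $K_{2j-1}(\Z)\otimes\Z_p$ as Soul\'e's cyclotomic element. Up to a power of $2$,
\[
|\operatorname{coker}h_j|=|K_{2j-2}(\Z)|.
\]
\item Let $j\ge2$ be even and $n\ge2j$. Then $h_j$ is onto after inverting $2$.
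\end{enumerate}
\end{theorem}

So every class in $K_{>0}(\Z)\otimes\Q$ is a rational multiple of the class of a Hamiltonian fibration. Integrally we get the following, where $n\ge 2j$ is understood.

\begin{corollary}\label{cor:vandiver}
An odd prime $p$ satisfies the Kummer--Vandiver conjecture if and only if $h_j\otimes\Z_{(p)}$ is onto for all $j\ge2$.
\end{corollary}

\begin{example}
Rognes \cite{Ro} proved that $K_4(\Z)=0$. Hence the tangent bundle of $S^6$, with its standard almost complex structure, generates $K_5(\Z)[1/2]$.
\end{example}

\subsection{An application to categorified $K$-theory}
Let $\Sat$ be the Waldhausen $\infty$-category of smooth and proper $\Z$-graded dg categories over $\Z$, with fully faithful functors as cofibrations. To\"en's secondary $K$-theory is $K^{(2)}(\Z)=K(\Sat)$, see \cite[\S5.4]{To} and \cite[\S6]{HSS}. Without periodicity the mechanism of \cite{S2} is not available, and we know of no earlier construction of a non-torsion class of positive degree.

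\begin{theorem}\label{thm:secondary}
The rank of $K^{(2)}_{2m}(\Z)$ is at least the number of partitions of $m$ into odd parts $\ge3$.
\end{theorem}

The rank is therefore positive in degree $6$ and in all even degrees $\ge10$, and it grows faster than any polynomial. By contrast, each $K_i(\Z)$ has rank at most one. The classes are built from the Fukaya categories of discs with stops, which arise as finite pieces of $\T(\R)$. They are detected by traces of Galois automorphisms, and a partition $(j_1,\dots,j_r)$ corresponds to the product of the Soul\'e characters of weights $j_1,\dots,j_r$.

\begin{remark}
Our fiber is not compact, and $h_j$ is not one of the maps defined in \cite{S3}. We make no claim about those maps, about the prime $2$, or about $K^{(2)}(\Q)$.
\end{remark}

\subsection{Earlier work}
The action of the symplectic group on $\T(\R^n)$ goes back to Tamarkin \cite{T2}. The $K$-theory of this category, without the action, was computed by Efimov \cite{Ef} and Zhang \cite{Zh}.

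In smooth topology, vector bundles are known to give generators of $K_{4k+1}(\Z)\otimes\Q$ through the construction of Hatcher and Waldhausen, by results of B\"okstedt \cite{Bo} and Igusa \cite{Ig}. This entered symplectic topology through generating functions in \cite{Kr,ACGK}, and it was our reason to expect Theorem \ref{thm:classical}. We do not prove or use a comparison with that construction.

The rotational symmetry of the categories of type $A$ is studied by Dyckerhoff--Kapranov \cite{DK} and Lurie \cite{Lu}. The idea that a Galois group should act on quantizations through odd Chern characters is due to Kontsevich \cite{Ko}. All the number theory that we need is quoted in Section \ref{sec:arith}.

\section{Preliminaries}
Categories are $\Z$-linear stable $\infty$-categories, and the small ones are idempotent complete.

\subsection{Tamarkin categories}
Let $\Sh(X)$ denote sheaves of complexes of abelian groups. Let $\T\subset\Sh(\R_t)$ be the image of the idempotent functor of $!$-convolution with $\Z_{[0,\infty)}$. It is symmetric monoidal under convolution, with unit $\one=\Z_{[0,\infty)}$, and it is generated under colimits and shifts by the invertible objects $\Z_{[c,\infty)}$. Set
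\[
\T(X)=\Sh(X)\otimes\T\subset\Sh(X\times\R_t).
\]
For a continuous function $f$ on $X$ put $e^f=\Z_{\{t+f(x)\ge0\}}$, so that $e^f\otimes e^g=e^{f+g}$. We write $\int$ for $!$-pushforward along a projection, and $\delta_Y$ for $\Z_Y\otimes\one$ when $Y\subset X$ is closed. A closed ray has no compactly supported cohomology, and this gives
\begin{equation}\label{eq:gauss}
\int_\R e^{x\theta}d\theta=\delta_0[-1],\qquad
\int_\R e^{-\theta^2}d\theta=\one,\qquad
\int_\R e^{\theta^2}d\theta=\one[-1].
\end{equation}

We write $K$ for Efimov's extension of $K$-theory to dualizable categories. It is functorial for functors whose right adjoint preserves colimits. For $X$ locally compact Hausdorff and $\C$ dualizable,
\begin{equation}\label{eq:efimov}
K(\Sh(X)\otimes\C)\simeq\Gamma_c(X;K(\C)),\qquad K(\T\otimes\C)\simeq\Sigma^{-1}K(\C),
\end{equation}
naturally in $\C$ and in proper maps of $X$. The same holds for any localizing invariant that commutes with filtered colimits. See \cite[Theorem 6.11]{Ef} and \cite[\S4]{Zh}. In particular $K(\T(\R^n))\simeq\Sigma^{-n-1}K(\Z)$, and for every commutative ring $R$,
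\begin{equation}\label{eq:basechange}
K(\T(\R^n))\otimes_{K(\Z)}K(R)\simeq K(\T(\R^n)\otimes R).
\end{equation}

\subsection{Arithmetic}\label{sec:arith}
Fix an odd prime $p$ and embeddings of $\Qb$ in $\mathbb C$ and in $\Qb_p$. Put $\zeta_N=e^{2\pi i/N}$ and
\[
\Gamma=\Gal(\Qb/\Q(\mu_{p^\infty})).
\]
The letter $N$ always denotes a power $p^r$ with $r\ge1$. We use the following known results.

(A1) For $j\ge2$ and $i=1,2$, the descent spectral sequence gives
\[
K_{2j-i}(\Z)\otimes\Z_p\cong H^i(\Z[1/p];\Z_p(j)).
\]
For odd $j\ge3$ we have $K_{2j-1}(\Z)[1/2]\cong\Z[1/2]$. For even $j$, the image of the $J$-homomorphism in $\pi^s_{2j-1}$ maps onto $K_{2j-1}(\Z)[1/2]$. See \cite[Chapter VI]{We}.

(A2) For odd $j\ge3$, Soul\'e's element $c_j\in H^1(\Z[1/p];\Z_p(j))$ is the limit of the corestrictions of $(1-\zeta_N)\otimes\zeta_N^{\otimes(j-1)}$. It is non-zero \cite{So}. By the theorem of Mazur and Wiles, the index of $\Z_pc_j$ equals $|H^2(\Z[1/p];\Z_p(j))|$, see \cite[\S6]{BK}. The restriction of $c_j$ to $\Gamma$ is the Soul\'e character $\kappa_j:\Gamma\to\Z_p(j)\cong\Z_p$. Set $\kappa_j^*=\kappa_j/(1-p^{j-1})$.

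(A3) The prime $p$ satisfies the Kummer--Vandiver conjecture if and only if $K_{4k}(\Z)\otimes\Z_p=0$ for all $k\ge1$ \cite{Ku}, \cite[\S VI.10]{We}.

For the last result let $n\ge3$. Let $T\subset SU(n)$ be the diagonal torus, $\chi_1,\dots,\chi_n$ its coordinate characters, and $G_N\subset T$ its $N$-torsion subgroup. Set
\[
\Lambda_n=\Z_p[[\chi_1-1,\dots,\chi_n-1]]/(\chi_1\cdots\chi_n-1)=\varprojlim_N R(G_N)\otimes\Z_p.
\]
Call $g\in G_N$ \emph{generic} if all $g_i$, and all $g_1\cdots g_i$ with $i<n$, differ from $1$. An element of $\Lambda_n$ is determined by its values at the generic points of all the $G_N$. Indeed, if these values vanish, then its product with all $\chi_i-1$ and $\chi_1\cdots\chi_i-1$, the latter for $i<n$, vanishes on every $G_N$, and $\Lambda_n$ is a domain.

Let $X_N\subset\mathbb P^{n-1}_{\Qb}$ be the Fermat hypersurface $\sum y_i^N=0$. For generic $g$, consider the part of $H^*(X_N;\Qb_p)$ on which each automorphism $y_i\mapsto\zeta_Ny_i$ acts by $g_i$. It is a line in degree $n-2$. Let $J_\sigma(g)$ be the scalar by which $\sigma\in\Gamma$ acts on it. With $x_i=\log\chi_i$, define
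\begin{equation}\label{eq:ihara}
I_\sigma=\exp\Big(\sum_{j\ge3\text{ odd}}\kappa^*_j(\sigma)\,\frac{x_1^j+\dots+x_n^j}{j!}\Big).
\end{equation}

(A4) We have $I_\sigma\in\Lambda_n$, and $J_\sigma(g)=I_\sigma(g)^{\pm1}$ for generic $g$. The sign depends only on conventions.

For $n=3$ this is the theorem of Ihara \cite{Ih}, with the coefficients determined by Anderson, Coleman and Ihara--Kaneko--Yukinari \cite{An,Co,IKY}. The general case follows by induction on $n$. By Weil's formula \cite[\S7]{De}, geometric Frobenius at a prime of $\Q(\mu_N)$ of norm $q$, prime to $p$, acts on the line above by $q^{-1}\prod_i(-\mathsf g(g_i))$. Here the $\mathsf g(g_i)$ are Gauss sums, and $\mathsf g(h)\mathsf g(h^{-1})=q$ because $N$ is odd. Chebotarev's theorem then gives
\[
J_\sigma(g_1,\dots,g_n)=J_\sigma\big(g_1,g_2,(g_1g_2)^{-1}\big)\,J_\sigma(g_1g_2,g_3,\dots,g_n).
\]
The series \eqref{eq:ihara} satisfy the same recursion, since only odd $j$ occur. For the same reason $I_\sigma(g^{-1})=I_\sigma(g)^{-1}$.

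\section{Outline}\label{sec:outline}
In Section \ref{sec:bundle} we construct a local system $\varepsilon$ of free rank one $K(\Z)$-modules on $BSU(n)$, with fiber $\Sigma^{n+1}K(\T(\R^n))$. Here we state the main computation and deduce part (1) of Theorem \ref{thm:classical}.

For a category $\C$ set
\[
\KK(\C)=L_{K(1)}K(\C\otimes\Qb),\qquad \KK=L_{K(1)}K(\Qb).
\]
By Suslin \cite{Su}, $\KK\simeq KU_p$, and $\pi_{2j}\KK=\Z_p(j)$ as a Galois module. Thus $\KK^0(BT)=\Lambda_n$ and $\KK^0(BG_N)=R(G_N)\otimes\Z_p$.

The Galois group acts on the local system $\varepsilon_\KK=\varepsilon\otimes_{K(\Z)}\KK$. Since $BSU(n)$ has only even cells, $\varepsilon_\KK$ is trivial if we forget this action. So $\pi_0$ of its spectrum of sections is free of rank one over $\KK^0(BSU(n))$. The group $\Gamma$ acts trivially on this ring, since it acts trivially on $\pi_*\KK$ and the Chern character is injective. Therefore $\sigma\in\Gamma$ acts on the sections by a unit
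\[
\Psi_\sigma\in\KK^0(BSU(n))^\times.
\]

\begin{theorem}\label{thm:galois}
The restriction of $\Psi_\sigma$ to $BT$ is $I_\sigma^{\pm1}$, with a sign independent of $\sigma$. Equivalently,
\[
\ch\Psi_\sigma=\exp\Big(\pm\sum_{j\ge3\text{ odd}}\kappa_j^*(\sigma)\ch_j\Big),
\]
where on the right $\ch_j$ refers to the universal bundle.
\end{theorem}

To prove it we restrict to $G_N$ and cut each coordinate plane of $\R^{2n}$ into $2N$ sectors. The categories of the sectors are permuted, so they do not contribute at a generic element of $G_N$. What remains is a smooth and proper category, whose $G_N$-equivariant objects are matrix factorizations of a Fermat polynomial. This is carried out in Sections \ref{sec:sectors} and \ref{sec:finish}. Section \ref{sec:secondary} uses the same categories to prove Theorem \ref{thm:secondary}.

\begin{proof}[Proof of Theorem \ref{thm:classical}, part (1)]
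Let $b:S^{2j}\to BSU(n)$ be a generator and put $x=h_j(b)$. The spectrum of sections of $b^*\varepsilon$ is the fiber of $\pm x:K(\Z)\to\Sigma^{1-2j}K(\Z)$. Hence $\pi_0$ of the sections of $b^*\varepsilon_\KK$ is an extension of Galois modules
\[
0\to\Z_p(j)\to V\to\Z_p\to0.
\]
Its cocycle records how the Galois group moves a null-homotopy of $x$ in $\KK$. This is the edge map of the descent spectral sequence. So the cocycle represents, up to sign, the image $x_p\in H^1(\Z[1/p];\Z_p(j))$ of $x$ under (A1).

On the other hand, $\sigma\in\Gamma$ acts on $V$ by $b^*\Psi_\sigma$. Since $\ch_j(b)=\pm1$, Theorem \ref{thm:galois} gives $b^*\Psi_\sigma=1\pm\kappa_j^*(\sigma)\beta_j$, where $\beta_j$ generates $\widetilde{KU}{}^0(S^{2j})$. So $x_p$ and a unit multiple of $c_j$ have the same restriction to $\Gamma$. For odd $j$ this restriction is injective: its kernel is $H^1(\Z_p^\times;\Z_p(j))$, which vanishes because $-1$ acts by $-1$.

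Thus $\Z_px_p=\Z_pc_j$ for every odd $p$. The assertions follow from (A1) and (A2).
\end{proof}

Part (2) is proved at the end of the next section. Corollary \ref{cor:vandiver} follows from the two parts and (A3).

\section{Construction of the bundle of categories}\label{sec:bundle}
Use coordinates $(x,\xi)$ on $\R^{2n}$. A quadratic form $Q(x,y,\theta)$ on $\R^n\times\R^n\times\R^k$ \emph{generates} $g\in Sp(2n,\R)$ if the map
\[
(x,y,\theta)\mapsto\big((x,-\partial_xQ),(y,\partial_yQ)\big)
\]
is an isomorphism from $\{\partial_\theta Q=0\}$ to the graph of $g$.

\begin{definition}
Let $g:\Delta^q\to Sp(2n,\R)$ be continuous. A \textbf{\emph{quantization}} of $g$ is a $\T(\Delta^q)$-linear endofunctor of $\T(\Delta^q\times\R^n)$ isomorphic to
\[
F\mapsto\int F(s,x)\,e^{Q_s(x,y,\theta)}\,dx\,d\theta\,[d],
\]
where $d\in\Z$ and $Q_s$ is a continuous family of forms generating $g(s)$.
\end{definition}

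\begin{lemma}\label{lem:quant}
Every $g$ has a quantization $\hat g$. It is an equivalence, it is unique up to shift, and its space of automorphisms is the discrete group $\{\pm1\}$. Quantizations are closed under composition and under pull-back in $\Delta^q$.
\end{lemma}
\begin{proof}
The claim about pull-back is clear. The form $Q_1(x,y,\theta_1)+Q_2(y,z,\theta_2)$, with auxiliary variables $(y,\theta_1,\theta_2)$, generates the composite. This proves the claim about composition.

Elements near the rotation $(x,\xi)\mapsto(\xi,-x)$, or near its inverse, are generated by forms with $k=0$. By composition, maps $g$ with values near $1$ have quantizations. Any $g$ is null-homotopic, and so is a finite product of such maps.

Suppose that $Q_s$ generates the identity. The kernel of its Hessian in $\theta$ is identified with the part of the diagonal where $x=y=0$, so it has constant dimension $n$. Choose a complement and complete the square, continuously in $s$. This gives
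\[
Q_s=q_s(\theta')+\langle\theta'',A_s(x,y)\rangle+R_s(x,y),
\]
with $q_s$ nondegenerate and $\theta''\in\R^n$. The linear map $A_s$ has kernel $\{x=y\}$. By Euler's identity $Q_s$ vanishes on $\{\partial_\theta Q_s=0\}$, so $R_s$ vanishes on $\{x=y\}$. Since $\Delta^q$ is contractible we may take $q_s$ to be constant and diagonal. By \eqref{eq:gauss}, $\int e^{Q_s}d\theta$ is a shift of $\delta_{\{x=y\}}$, the kernel of the identity functor. Invertibility and uniqueness follow.

Finally, this kernel is the constant sheaf on a contractible closed set. Its endomorphism complex is therefore $\Z$.
\end{proof}

Let $H_q$ be the discrete group of continuous maps $\Delta^q\to SU(n)$, so that $|BH_\bullet|\simeq BSU(n)$. Let $\widetilde H_q$ be the union of those components of $H_q\times\operatorname{Aut}_{\T(\Delta^q)}\T(\Delta^q\times\R^n)$ which consist of pairs $(g,\hat g)$. By the lemma, $B\widetilde H_q\to BH_q$ has connected fiber whose only homotopy groups are $\pi_1=\Z$ and $\pi_2=\Z/2$. The simplicial operators induce equivalences of fibers. Hence all these fibrations are pulled back from the realization
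\begin{equation}\label{eq:gerbe}
|B\widetilde H_\bullet|\to BSU(n).
\end{equation}
Since $BSU(n)$ is $3$-connected, \eqref{eq:gerbe} has a section, unique up to homotopy. It gives actions of $H_q$ on $\T(\Delta^q\times\R^n)$, coherently in $q$.

In other words, we have a functor $[q]\mapsto\T(\Delta^q\times\R^n)$ on the Grothendieck construction of $BH_\bullet$, a category with classifying space $BSU(n)$. Given an $SU(n)$ fibration over $X$, trivializing it over each simplex gives a contravariant functor on the simplex category of $X$. This is our bundle of categories.

All morphisms act by proper pull-backs composed with equivalences, and by \eqref{eq:efimov} they induce equivalences on $K$-theory. So $\Sigma^{n+1}K(-)$ defines a local system $\varepsilon$ on $BSU(n)$. Taking $q=0$, we see that each finite subgroup $G\subset SU(n)$ acts on $\T(\R^n)$, and that $\varepsilon|_{BG}$ is given by the induced action on $K$-theory.

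\begin{proof}[Proof of Theorem \ref{thm:classical}, part (2)]
If $g$ takes values in $SO(n)$, pushforward along $(s,x)\mapsto(s,g(s)x)$ is a quantization, with $Q_s=\langle\theta,y-g(s)x\rangle$. This defines a lift of $BSO(n)\to BSU(n)$ through \eqref{eq:gerbe}. Over $S^{2j}$ any two lifts are homotopic.

Let $E\to S^{2j}$ be a real vector bundle of rank $n$. By the above, the bundle of categories of $E\otimes\mathbb C$ takes a simplex $c$ to $\T(c^*E)$. By \eqref{eq:efimov}, the associated local system is $K(\Z)\wedge S^{n-E}$. So on $\pi_{2j}BSO(n)$ the map $h_j$ is, up to sign, the $J$-homomorphism followed by $\pi^s_{2j-1}\to K_{2j-1}(\Z)$. For $n\ge2j$ the map $\pi_{2j}BSO(n)\to\pi_{2j}BSO$ is onto, and (A1) finishes the proof.
\end{proof}

\section{Towards the proof of Theorem \ref{thm:galois}}\label{sec:sectors}

\subsection{Categories of paracyclic sets}\label{sec:para}
We recall a model from \cite{DK}. A \emph{paracyclic set} is an ordered set $S\cong\Z$ with an automorphism $\tau$ such that $\tau s>s$. Its \emph{size} $|S|$ is the number of $\tau$-orbits, and we always assume $|S|\ge3$. Write $s^-<s<s^+$ for consecutive elements.

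Consider finite direct sums of symbols $s[d]$, subject to $(\tau s)[d]=s[d+2]$. Morphisms are freely spanned by arrows $s\to t$ of degree $0$, one for each $s\le t$, and their shifts. The arrows $s\to\tau s$ form a central element $w$ of degree $2$. A \emph{factorization} is such a sum with an endomorphism $D$ of degree $1$ satisfying $D^2=w$. Factorizations form a dg category. For $s\le t\le\tau s$, the arrows $s\to t\to\tau s$ make $C(s,t)=s[1]\oplus t$ a factorization. Let $\A(S)$ be the category generated by these objects, and put $C(s)=C(s,s^+)$.

Discarding all non-identity arrows defines a functor
\[
\operatorname{gr}=(\operatorname{gr}_s):\A(S)\to\mathcal Z(S)\simeq\Perf(\Z)^{|S|}.
\]
Here $\mathcal Z(S)$ is defined in the same way, with only identity arrows, with $w=0$, and allowing all factorizations. There are exact triangles $C(s,t)\to C(s,u)\to C(t,u)$, and $C(s,\tau s)\simeq0$. Moreover
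\begin{equation}\label{eq:corep}
\Hom(C(s),X)\simeq\operatorname{gr}_sX[-1],
\end{equation}
because precomposition with $s\to s^+$ is injective with cokernel $\operatorname{gr}_sX$. So $\Hom(C(s),C(t))$ is a shift of $\Z$ if $t$ equals $s$ or $s^-$ modulo $\tau$, and is zero otherwise. Any $|S|-1$ consecutive objects $C(s)$ form a full exceptional collection. In particular $\A(S)$ is smooth and proper.

Let $\A_N=\A(\Z)$, with $\tau s=s+2N$, and let $\rho$ be its autoequivalence $s\mapsto s+1$. This is a category of graded matrix factorizations of $z^{2N}$ over $\Z$, and $\rho$ is the shift of grading.

\begin{lemma}\label{lem:rigid}
Let $r$ be an autoequivalence of a category $\mathcal B$, and let $C_k=r^kC_0$ for some object $C_0$. Suppose that $C_{2N}$ is a shift of $C_0$ and that $C_0,\dots,C_{2N-2}$ generate. Suppose also that $\Hom(C_k,C_l)$ is a shift of $\Z$ for $l\equiv k,k-1\pmod{2N}$ and is zero otherwise. Then there is an equivalence $\mathcal B\simeq\A_N$ taking $r$ to a shift of $\rho$.
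\end{lemma}
\begin{proof}
After shifting the objects, $C_0\oplus\dots\oplus C_{2N-2}$ is a tilting object. Its endomorphism ring $R$ is the path algebra of the linear quiver modulo paths of length two. The same is true in $\A_N$, so there is an equivalence matching $C_k$ with a shift of $C(k)$ for $0\le k\le2N-2$. It also matches them for $k=2N-1$, since $C_{2N-1}$ is the exceptional generator of the right orthogonal of $C_1,\dots,C_{2N-2}$.

Thus $r^{-1}\rho$ fixes each $C(k)$ up to shift. The shifts agree, because neighboring objects have non-zero $\Hom$. After a shift, $r^{-1}\rho$ comes from an automorphism of $R$ fixing the vertices. Such an automorphism multiplies the arrows by signs, and so is inner.
\end{proof}

\subsection{The categories of sectors}
Let $n=1$. Cut the plane along $N$ lines through the origin, at equal angles, one of them being $\{x=0\}$. Let $a_1<\dots<a_{N-1}$ be the slopes of the others, and put $a_0=-\infty$, $a_N=\infty$. Write
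\[
U^\pm_{a,b}=\{\pm x>0,\ a<\xi/x<b\}.
\]
Our $2N$ \emph{sectors} are the sets $U^\pm_{a_i,a_{i+1}}$. Let $r$ be a quantization of the clockwise rotation by $\pi/N$, which permutes them cyclically.

Multiplication by $e^{cx^2/2}$ quantizes $(x,\xi)\mapsto(x,\xi+cx)$. Pushforward by $x\mapsto\lambda x$ quantizes $(x,\xi)\mapsto(\lambda x,\xi/\lambda)$. The Fourier transform $\mathsf F$, with kernel $e^{-xy}$, quantizes $(x,\xi)\mapsto(\xi,-x)$. Put $E_a^\pm=\delta_{\{\pm x\ge0\}}\otimes e^{ax^2/2}$. We have
\begin{equation}\label{eq:fourier}
\mathsf F(E^+_0)=\Z_{\{y>0,\ t\ge0\}},\qquad \mathsf F(E_1^+)=\Z_{\{y>0,\ 0\le t<y^2/2\}}.
\end{equation}
Indeed, the stalk of $\mathsf F(E_a^+)$ at $(y,t)$ is the compactly supported cohomology of $\{x\ge0:\ t+ax^2/2-xy\ge0\}$. For $a=0,1$ this set has a compact component exactly on the displayed regions, and that component is an interval containing $0$. Any other component is a closed ray. So restriction to $x=0$ identifies $\mathsf F(E_a^+)$ with the stated subsheaf of $\Z_{\{t\ge0\}}$.

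Let $\mathcal D_+\subset\T(\R)$ consist of the objects vanishing on $\{x\le0\}$. For an open half-plane $H=g\{x>0\}$, with $g\in SL_2(\R)$, put $\mathcal D_H=\hat g\mathcal D_+$. This is well defined, as the stabilizer of $\{x>0\}$ is generated by the shears and positive dilations above. For a sector $U$ put
\[
\mathcal S_U=\bigcap_{H\supset U}\mathcal D_H .
\]
By construction $r$ permutes the $\mathcal S_U$ as it permutes the sectors.

\begin{lemma}\label{lem:sectors}
The $2N$ categories $\mathcal S_U$ are mutually orthogonal. Their direct sum consists of the objects $F$ such that
\[
F|_{x=0}=0,\qquad\int_{\pm x>0}F\,e^{-a_ix^2/2}\,dx=0\quad(1\le i\le N-1).
\]
\end{lemma}
\begin{proof}
The functor $\mathsf F$ takes convolution in $x$ to tensor product. By \eqref{eq:fourier} it takes $\Z_{(0,\infty)}\otimes\one$ to $\delta_{\{y\le0\}}[-1]$. Hence $F$ lies in $\mathcal D_{\{\xi>0\}}=\mathsf F^{-1}\mathcal D_+$ if and only if its convolution with $\Z_{(0,\infty)}$ vanishes. That is,
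\begin{equation}\label{eq:halfplane}
\int_{x<x_0}F\,dx=0\quad\text{for all }x_0.
\end{equation}
For $F\in\mathcal D_+$, let $\mathsf LF$ be its Fourier transform in the coordinate $u=x^2/2$ on $(0,\infty)$. The functor $\mathsf L:\mathcal D_+\to\T(\R)$ is fully faithful, and the stalk of $\mathsf LF$ at $c$ is $\int_{x>0}Fe^{-cx^2/2}dx$.

Condition \eqref{eq:halfplane} is unaffected by this change of coordinate. So $F\in\mathcal D_+$ lies in $\mathcal D_{\{\xi>0\}}$ exactly when $\mathsf LF$ vanishes on $(-\infty,0]$. Applying a shear, it lies in $\mathcal D_{\{\xi>cx\}}$ exactly when $\mathsf LF$ vanishes on $(-\infty,c]$. In the same way, it lies in $\mathcal D_{\{\xi<cx\}}$ exactly when $\mathsf LF$ vanishes on $[c,\infty)$.

The half-planes containing $U=U^+_{a,b}$ are $\{x>0\}$, the $\{\xi>cx\}$ with $c\le a$, and the $\{\xi<cx\}$ with $c\ge b$. Therefore $\mathcal S_U$ consists of the $F\in\mathcal D_+$ such that $\mathsf LF$ vanishes outside $(a,b)$. The reflection $x\mapsto-x$ gives the corresponding statement on the left. The lemma follows, because sheaves on a disjoint union of open sets, extended by zero, decompose as an orthogonal direct sum.
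\end{proof}

\subsection{The quotient by the sectors}
Let $\mathcal B\subset\T(\R)$ be the thick subcategory generated by the $2N-1$ objects $\delta_0$ and $E^\pm_{a_i}$, $1\le i\le N-1$.

\begin{lemma}\label{lem:quotient}
The functor $\Ind(\mathcal B)\otimes\T\to\T(\R)$ is fully faithful. It has a $\T$-linear left adjoint, whose kernel is $\bigoplus_U\mathcal S_U$.
\end{lemma}
\begin{proof}
For each generator $E$, the functor $M\mapsto E\otimes M$ from $\T$ to $\T(\R)$ has a $\T$-linear left adjoint $\Phi_E$. By Verdier duality,
\[
\Phi_{\delta_0}F=F|_{x=0},\qquad\Phi_{E_a^\pm}F=\int_{\pm x>0}F\,e^{-ax^2/2}dx\,[1].
\]
As in \eqref{eq:gauss}, $\int_{x>0}e^{cx^2}dx[1]$ is $\one$ for $c\ge0$ and is zero for $c<0$. Each generator is the constant sheaf on a closed subset of the $(x,t)$-plane. We find that $\Phi_E(E')=\one$ if the support of $E'$ contains that of $E$, and that $\Phi_E(E')=0$ otherwise.

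Accordingly $\Hom(E',E)$ is either $\Z$, generated by restriction, or zero. Moreover
\[
\Hom(E'\otimes M',E\otimes M)=\Hom(E',E)\otimes\Hom_\T(M',M).
\]
The generators form an exceptional collection, so every object of $\Ind(\mathcal B)\otimes\T$ is a finite extension of objects $E\otimes M$. This proves full faithfulness.

The image is generated by a finite semi-orthogonal collection of subcategories whose inclusions have left adjoints. So its inclusion has a left adjoint, with kernel $\bigcap_E\ker\Phi_E$. This kernel is identified by Lemma \ref{lem:sectors}. The adjoint is $\T$-linear because $\T$ is generated by invertible objects.
\end{proof}

\begin{lemma}\label{lem:rotation}
The functor $r$ preserves $\mathcal B$, and there is an equivalence $\mathcal B\simeq\A_N$ taking $r$ to a shift of $\rho$.
\end{lemma}
\begin{proof}
Put $E^\pm_{-\infty}=\delta_0$ and $E^\pm_\infty=0$. For any $U=U^\pm_{a,b}$ with $a<b$ not both infinite, set
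\[
C_U=\operatorname{Cone}(E_b^\pm\to E_a^\pm).
\]
We claim that $\hat gC_U$ is a shift of $C_{gU}$ whenever $U$ and $gU$ are both of this form. This is clear for shears and for dilations of either sign. These contain the stabilizer of $U^+_{0,\infty}$, and they move any $U$ to one of $U^+_{0,\infty}$, $U^+_{-\infty,0}$, $U^+_{-1,0}$. So it suffices to check the claim for elements joining these three orbits. The rotation quantized by $\mathsf F$ takes $U^+_{0,\infty}$ to $U^+_{-\infty,0}$ and $U^+_{1,\infty}$ to $U^+_{-1,0}$. In these two cases the claim is \eqref{eq:fourier}.

Hence $r$ permutes the objects $C_U$ of the $2N$ sectors cyclically, up to shift. They generate $\mathcal B$, even if $U^-_{a_{N-1},\infty}$ is omitted. By rotation, any one of them may be omitted.

For $U=U^+_{a_{N-1},\infty}$ we have $C_U=E^+_{a_{N-1}}$. By the previous proof, $\Hom(C_U,C_{U'})$ is $\Z$ for $U'=U$ and for the counterclockwise neighbor $U'=U^-_{-\infty,a_1}$. It is zero for the other sectors. Rotating, we see that Lemma \ref{lem:rigid} applies.
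\end{proof}

\section{Finishing up the proof of Theorem \ref{thm:galois}}\label{sec:finish}
Let $n\ge3$, $N\ge n$ and $G=G_N$. Write $\Z^n_0=\{\nu\in\Z^n:\sum\nu_i=0\}$. We identify $G$ with $\Z_0^n/N\Z^n_0$, where $\nu$ rotates the $i$'th coordinate plane clockwise by $2\pi\nu_i/N$. Since $\rho^{2N}=[2]$, the functors $\bigotimes_i\rho^{2\nu_i}$ define a strict action of $G$ on $\A_N^{\otimes n}$.

Call a $\KK$-module with $G$-action \emph{negligible} if it is coinduced from $\ker\chi_i$ for some $i$. The element $\chi_i-1\in\KK^0(BG)$ acts as zero on such a module.

\begin{proposition}\label{prop:filtration}
There is a chain of maps of perfect $\KK$-modules, equivariant for $G\times\Gamma$,
\[
\Sigma^{-n}\varepsilon_\KK|_{BG}=V_0\to V_1\to\dots\to V_n=\KK(\A_N^{\otimes n}),
\]
each of which has negligible fiber.
\end{proposition}
\begin{proof}
The category $\T(\R^n)$ is the $n$'th tensor power of $\T(\R)$ over $\T$. Let $\C_i$ be obtained by replacing the first $i$ factors with $\Ind(\mathcal B)\otimes\T$. The adjunction of Lemma \ref{lem:quotient} is $\T$-linear and both functors preserve colimits, so it persists under these tensor products. We get full subcategories
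\[
\T(\R^n)=\C_0\supset\dots\supset\C_n=\Ind(\mathcal B^{\otimes n})\otimes\T.
\]
The element $\nu\in G$ acts by a shift of $\bigotimes r^{2\nu_i}$. So $G$ preserves each $\C_i$, as well as the full subcategory $\mathcal B^{\otimes n}$.

The left adjoint $\C_{i-1}\to\C_i$ is then $G$-equivariant. Its kernel is a direct sum indexed by the sectors in the $i$'th plane. These summands are permuted by $G$ with stabilizer $\ker\chi_i$. Put $V_i=\Sigma\KK(\C_i)$. By the localization sequence the fibers are negligible. By \eqref{eq:efimov} and \eqref{eq:basechange} the $V_i$ are perfect, $V_0$ is as stated, and $V_n=\KK(\mathcal B^{\otimes n})$.

It remains to compare the two actions of $G$ on $\mathcal B^{\otimes n}\simeq\A_N^{\otimes n}$. By Lemma \ref{lem:rotation}, the two functors attached to an element of $G$ differ by a shift. The shift is zero since both have finite order. So the two maps $BG\to B\operatorname{Aut}(\A_N^{\otimes n})$ agree on $\pi_1$. Now $\A_N^{\otimes n}=\Perf(R^{\otimes n})$, where $R^{\otimes n}$ is an ordinary torsion-free ring with center $\Z$. Its Hochschild cohomology is $\Z$ in degree $0$ and vanishes in negative degrees. So the target has $\pi_2=\{\pm1\}$ and no higher homotopy. As $|G|$ is odd, the two maps are homotopic.
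\end{proof}

For a $\KK$-module $V$ with $G$-action and $g\in G$, put
\[
V_g=\pi_*(V^{hG})\otimes_{R(G)\otimes\Z_p}\Qb_p,
\]
where characters are evaluated at $g$. This takes fiber sequences to exact sequences, and for generic $g$ it kills negligible modules. So by the proposition,
\begin{equation}\label{eq:scalar}
\sigma\in\Gamma\text{ acts on }\KK(\A_N^{\otimes n})_g\text{ by the scalar }\Psi_\sigma(g),\quad g\text{ generic.}
\end{equation}
We now find the cohomology of the Fermat hypersurface inside this space.

\subsection{Passing to matrix factorizations}
Let $L=\Z^n/2N\Z_0^n$, and grade $\Qb[z_1,\dots,z_n]$ by $\deg z_i=e_i\in L$. Put $W=\sum z_i^{2N}$. The tensor product of factorizations identifies $\A_N^{\otimes n}\otimes\Qb$ with the category $\MF^L(W)$ of $L$-graded matrix factorizations \cite{FU}. The group $G=2\Z_0^n/2N\Z_0^n\subset L$ acts by shifts of grading.

An $L$-graded module with a $G$-equivariant structure is the same as an $L/G$-graded module. In characteristic zero taking invariants is exact, and every equivariant object is a summand of an induced one. Hence $\MF^L(W)^{hG}\simeq\MF^{L/G}(W)$.

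By \cite[Theorem C]{CMNN}, $K(1)$-local $K$-theory of $\Q$-linear categories commutes with homotopy fixed points of finite $p$-groups. This gives
\[
\KK(\A_N^{\otimes n})^{hG}\simeq L_{K(1)}K\big(\MF^{L/G}(W)\big),
\]
compatibly with $\Gamma$ and $R(G)$. On the right, $\chi_i$ acts by twisting the equivariant structure. Extend $\chi_i$ to the character of $L$ which sends $e_i$ to $\zeta_{2N}^{\pm1}$ and the other $e_k$ to $1$. Rescaling graded pieces by this character identifies the twist with the substitution $z_i\mapsto\zeta_{2N}^{\pm1}z_i$. The sign does not depend on $i$.

In $L/G$ all the $2e_i$ are equal to a single element $\ell$ of infinite order. The polynomials with degree in $\Z\ell$ are exactly the polynomials in $y_i=z_i^2$. Extension of scalars gives a functor
\[
\MF^{\Z}\Big(\sum y_i^N\Big)\to\MF^{L/G}(W).
\]
It has a left inverse, which takes the part with degrees in $\Z\ell$. So it is injective on $K(1)$-local $K$-groups. It is defined over $\Q$, and it takes the substitution $y_i\mapsto\zeta_N^{\pm1}y_i$ to the action of $\chi_i$.

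\subsection{Passing to the Fermat hypersurface}
Since $N\ge n$, Orlov's theorem \cite{Or} embeds $\Perf(X_N)$ as an admissible subcategory of $\MF^\Z(\sum y_i^N)$. The embedding takes $F$ to the image of $\bigoplus_{d\ge0}R\Gamma(F(d))$ in the graded singularity category. In particular it commutes with diagonal substitutions and with the Galois group.

Let $g$ be generic. Consider Thomason's spectral sequence \cite{Th}
\[
H^a(X_N;\Z_p(b))\Rightarrow\pi_{2b-a}L_{K(1)}K(X_N),
\]
tensored with $\Qb_p$. Its eigenspace for $g^{\pm1}$ is concentrated in $a=n-2$, and so survives. Combining the injections above, we get a non-zero subspace of $\KK(\A_N^{\otimes n})_g$ on which $\sigma$ acts by $J_\sigma(g^{\pm1})$. By \eqref{eq:scalar} and (A4),
\[
\Psi_\sigma(g)=I_\sigma(g)^{\pm1}
\]
for all $\sigma\in\Gamma$ and all generic $g\in G_N$. The sign depends at most on $N$.

One of the signs works for infinitely many $N$, and hence for all $N$, because the groups $G_N$ are nested. Elements of $\Lambda_n$ are determined by their generic values. This proves Theorem \ref{thm:galois}. \qed

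\section{Cycles of smooth and proper categories and rank bounds}\label{sec:secondary}
The category $\T(\R^n)$ is not in $\Sat$, and the finite groups $G_N$ have no rational homology. To prove Theorem \ref{thm:secondary} we combine the categories $\A(S)$ of all sizes into a single virtual bundle. The point is that $[\mathcal Z(S)]-[\A(S)]$ does not change when $S$ is enlarged.

\subsection{The cycles}
Call an inclusion $S\subset S'$ of paracyclic sets \emph{elementary} if $S'\setminus S$ contains no two consecutive elements of $S'$. The induced functors $\A(S)\to\A(S')$ and $\mathcal Z(S)\to\mathcal Z(S')$ are fully faithful and commute with $\operatorname{gr}$.

\begin{lemma}\label{lem:cofiber}
For an elementary inclusion, $\operatorname{gr}$ induces an equivalence
\[
\A(S')/\A(S)\simeq\mathcal Z(S')/\mathcal Z(S).
\]
\end{lemma}
\begin{proof}
Consider the exceptional objects $C(s)$, for $s\in S'\setminus S$ modulo $\tau$. By \eqref{eq:corep} they are mutually orthogonal, and left orthogonal to $\A(S)$. Together with $\A(S)$ they generate $\A(S')$, by the triangles $C(s^-)\to C(s^-,s^+)\to C(s)$. Finally, $\operatorname{gr}C(s)=s[1]$ modulo $\mathcal Z(S)$.
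\end{proof}

Let $Y_q$ be the groupoid of chains $S_0\subset\dots\subset S_q$ such that $S_0\subset S_q$ is elementary. Let $Y=|Y_\bullet|$. This space is modeled on the cube complexes used for Thompson's groups \cite{Fa}.

\begin{lemma}\label{lem:finitetype}
The homology groups of $Y$ are finitely generated.
\end{lemma}
\begin{proof}
Filter $Y$ by the size $l$ of $S_q$. Each filtration quotient is the pointed homotopy orbit space of an action of $\operatorname{Aut}(S_q)=\Z$ on a finite complex. For $l\ge6$ this complex is the suspension of the complex of independent sets of vertices in an $l$-cycle. By \cite{Koz}, the independence complex is homotopy equivalent to a wedge of spheres of dimension at least $(l-4)/3$. So only finitely many $l$ contribute in each degree.
\end{proof}

The flags $\A(S_0)\subset\dots\subset\A(S_q)$ define a map from $Y_\bullet$ to the simplicial path space of Waldhausen's $S_\bullet$-construction on $\Sat$. The flags $\mathcal Z(S_0)\subset\dots\subset\mathcal Z(S_q)$ define another. By Lemma \ref{lem:cofiber}, $\operatorname{gr}$ identifies their projections to the $S_\bullet$-construction itself, which are the flags of quotients. The path space is contractible. So, as in \cite{GG}, we get a map to the loop space,
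\[
f_1:Y\to\Omega^\infty K^{(2)}(\Z),
\]
whose restriction to $Y_0$ is $S\mapsto[\mathcal Z(S)]-[\A(S)]$.

The symmetric monoidal functor $\Z\to\operatorname{Pic}(\Z)$, $d\mapsto\Z[2d]$, deloops to a map of $E_\infty$-groups from $\Theta=B\Z$ to $\operatorname{Pic}(\Sat)$. In this way $\Theta$ acts on $\Sat$. It also acts on $Y_\bullet$, through the central automorphism $\tau$. On our dg models $\tau$ acts strictly as $[2]$, so $f_1$ is $\Theta$-equivariant.

The tensor product makes $K^{(2)}(\Z)$ a ring spectrum \cite{To,Ba}, and the $n$-fold product is equivariant for the sum map $\Theta^n\to\Theta$. The fiber $\Theta_0=B\Z_0^n$ of this map therefore acts trivially on the target. The product of $n$ copies of $f_1$ descends to
\[
f:Y^{(n)}:=(Y^n)_{h\Theta_0}\to\Omega^\infty K^{(2)}(\Z).
\]
By Lemma \ref{lem:finitetype} and the Serre spectral sequence, $Y^{(n)}$ has finitely generated homology groups.

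Take $S=\Z$ with $\tau s=s+2N$. Its even translations give a $\Theta$-equivariant map $B(2\Z)\to Y_0$, and hence a map
\[
i_N:BG_N=B(2\Z_0^n/2N\Z_0^n)\to Y^{(n)}.
\]
The composite $f\circ i_N$ is the signed sum of the $2^n$ categories with $G_N$-action obtained by expanding $([\mathcal Z(S)]-[\A_N])^{\otimes n}$.

The restriction of $i_{pN}$ to $BG_N$ is homotopic to $i_N$. To see this, pass from $\Z$ to $p\Z$ by removing one orbit of $2p\Z$ at a time. Each step is an elementary inclusion invariant under $2p\Z$, and so gives a $\Theta$-equivariant homotopy of maps $B(2p\Z)\to Y$.

\subsection{Galois traces}
Let $\mathcal O$ be the ring of integers of $\mathbb C_p$, and let $\Gamma_p\subset\Gamma$ be the decomposition group $\Gal(\Qb_p/\Q_p(\mu_{p^\infty}))$. For $\C\in\Sat$ put
\[
\EE(\C)=L_{K(1)}TC(\C\otimes\mathcal O).
\]
The $\Gamma_p$-equivariant maps
\[
K(\C\otimes\Qb)\to K(\C\otimes\mathbb C_p)\leftarrow K(\C\otimes\mathcal O)\to TC(\C\otimes\mathcal O)
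\]
are $K(1)$-equivalences for $\C=\Perf(\Z)$ \cite{Su,He,BCM}. So $\EE(\C)$ is always a $\KK$-module, and $\EE(\C)\simeq\KK(\C)$ naturally when $\C$ has a full exceptional collection. We use $\EE$ because of the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:perfect}
For every $\C\in\Sat$, the $\KK$-module $\EE(\C)$ is perfect.
\end{lemma}

An element $\sigma\in\Gamma_p$ acts trivially on $\pi_*\KK$. By \cite{GH} it is homotopic to the identity as an $E_\infty$-automorphism of $\KK$. Thus it defines a natural $\KK$-linear automorphism of $\EE(\C)$. Since $\EE$ is a localizing invariant, $\C\mapsto(\EE(\C),\sigma)$ is an exact functor from $\Sat$ to perfect $\KK$-modules with an automorphism. Composing with the trace map from the $K$-theory of endomorphisms gives a map of spectra
\[
\Tr_\sigma:K^{(2)}(\Z)\to\KK .
\]
Put $t_\sigma=\Tr_\sigma\circ f\in\KK^0(Y^{(n)})$.

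\begin{proposition}\label{prop:trace}
For $n\ge3$ and every $N$, the class $i_N^*t_\sigma$ is the restriction of $\Psi_\sigma$ to $BG_N$.
\end{proposition}
\begin{proof}
The classes $i_N^*t_\sigma$ are compatible, so they define an element of $\Lambda_n$. It suffices to evaluate it at generic $g\in G_N$, for large $N$.

The trace of an equivariant endomorphism of a negligible module is killed by some $\chi_i-1$. So it vanishes at $g$. In the expansion of $f\circ i_N$, every term with a factor $\mathcal Z(S)$ gives a negligible module. The remaining term is $(-1)^n[\A_N^{\otimes n}]$. By Proposition \ref{prop:filtration} and additivity of traces, the trace of $\sigma$ on $\KK(\A_N^{\otimes n})$ has the value $(-1)^n\Psi_\sigma(g)$ at $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:secondary}]
Take $p=3$ and $n\ge\max(m,3)$.

We first show that $\kappa_j$ is non-zero on $\Gamma_p$. It is non-zero on $\Gamma$, by (A2) and the injectivity of restriction noted in Section \ref{sec:outline}. It is unramified away from $p$, and conjugation by $\Gal(\Qb/\Q)$ multiplies it by the $j$'th power of the cyclotomic character. If it vanished on $\Gamma_p$, it would cut out a non-trivial unramified abelian pro-$p$ extension of $\Q(\mu_{p^\infty})$. There is none, because $3$ is a regular prime.

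The restrictions $\kappa_j|_{\Gamma_p}$ have distinct weights under conjugation, so they are linearly independent. Any $l$ of them therefore map $\Gamma_p$ onto an open subgroup of $\Z_p^l$. Hence the monomials $\kappa^*_\lambda=\prod_i\kappa^*_{\lambda_i}$ are linearly independent functions on $\Gamma_p$. Here $\lambda$ runs over the set $\mathcal P$ of partitions of $m$ into odd parts $\ge3$.

By Theorem \ref{thm:galois},
\[
\ch_m(\Psi_\sigma|_{BT})=\sum_{\lambda\in\mathcal P}\alpha_\lambda\,\kappa_\lambda^*(\sigma)\prod_i\big(x_1^{\lambda_i}+\dots+x_n^{\lambda_i}\big),\qquad\alpha_\lambda\in\Q^\times.
\]
As $n\ge m$, these products of power sums are linearly independent in $H^{2m}(BT;\Q_p)$. So we can choose $|\mathcal P|$ elements $\sigma_k\in\Gamma_p$ for which the classes $\ch_m(\Psi_{\sigma_k}|_{BT})$ are linearly independent.

We claim that the classes $\ch_m(t_{\sigma_k})\in H^{2m}(Y^{(n)};\Q_p)$ are linearly independent too. Let $s_m=m!\ch_m$, regarded as an integral polynomial in the Chern classes. Suppose $\sum_kb_k\ch_m(t_{\sigma_k})=0$ with $b_k\in\Z_p$. Since $Y^{(n)}$ has finitely generated homology, there is an $e$ such that
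\[
p^e\sum_kb_ks_m(t_{\sigma_k})=0\quad\text{in }H^{2m}(Y^{(n)};\Z_p).
\]
By Proposition \ref{prop:trace}, the class $p^e\sum_kb_ks_m(\Psi_{\sigma_k}|_{BT})$ restricts to zero on every $BG_N$. The kernel of $H^{2m}(BT;\Z_p)\to H^{2m}(BG_N;\Z_p)$ consists of multiples of $N$. So this class is zero, and all $b_k$ vanish.

Finally, the composite
\[
H_{2m}(Y^{(n)};\Q)\xrightarrow{f_*}K^{(2)}_{2m}(\Z)\otimes\Q\xrightarrow{\Tr_{\sigma_k}}\pi_{2m}\KK\otimes\Q=\Q_p
\]
is the pairing with $\ch_m(t_{\sigma_k})$. Thus $K^{(2)}_{2m}(\Z)\otimes\Q$ has $|\mathcal P|$ homomorphisms to $\Q_p$ that are linearly independent over $\Q_p$. Its dimension is therefore at least $|\mathcal P|$.
\end{proof}

\appendix
\section{Finiteness of $K(1)$-local topological cyclic homology}\label{app}
Realizations of this kind for smooth and proper categories are studied in \cite{PV,Ma}. We give a direct proof of the statement that we need.

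\begin{proof}[Proof of Lemma \ref{lem:perfect}]
All spectra are $p$-completed. We use the following facts from \cite[\S6]{BMS} and \cite{He}.
\begin{itemize}
\item $TC^-_*(\mathcal O)=A_{\inf}[u,v]/(uv-d)$, where $A_{\inf}=W(\mathcal O^\flat)$, $A_{\inf}/d=\mathcal O$, and $v$ has degree $-2$. Inverting $v$ gives $TP_*(\mathcal O)$.
\item The canonical map $TC^-\to TP$ is $A_{\inf}$-linear, and the cyclotomic Frobenius $\varphi$ is Frobenius-semilinear.
\item For an $\mathcal O$-linear category $\mathcal E$, we have $TP(\mathcal E)/d=HP(\mathcal E/\mathcal O)$.
\item The Bott element maps to $\mu v^{-1}\in TP_2(\mathcal O)$, where $\mu$, like $d$, reduces modulo $p$ to a non-zero non-unit of the rank one valuation ring $\mathcal O^\flat$.
\end{itemize}
Let $\mathcal E=\C\otimes\mathcal O$. Since $\C$ is dualizable, $HH(\C/\Z)$ is a perfect complex and $THH(\mathcal E)$ is bounded below. Consider the $\mathcal O^\flat$-module $M=\pi_i(TP(\mathcal E)/p)$.

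The spectrum $TC^-(\mathcal E)$ is a limit over the skeleta of $BS^1$, and on each term $d=uv$ is nilpotent. So its homotopy groups modulo $p$ are derived $d$-complete. In very negative degrees they agree with those of $TP(\mathcal E)$. By periodicity, $M$ is derived $d$-complete.

The module $M/d$ embeds in $HP_i(\C\otimes\mathbb F_p/\mathbb F_p)\otimes_{\mathbb F_p}\mathcal O^\flat/d$, which is finite free over $\mathcal O^\flat/d$. Any submodule of a finite free module becomes contained in a finitely generated submodule of itself after multiplication by any given non-unit. This is clear in rank one, and follows in general by induction.

Apply this to an element $\varpi$ with $\varpi^2=d$, and lift the generators to $M$. The quotient $M'$ of $M$ by these finitely many elements is derived complete and satisfies $\varpi M'=\varpi\cdot\varpi M'$. By the derived Nakayama lemma $\varpi M'=0$. So $M[1/d]$ is finite dimensional over the algebraically closed field $\mathcal O^\flat[1/d]$.

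Modulo $p$, $K(1)$-localization inverts the Bott element. Hence
\[
\pi_i(L_{K(1)}TP(\mathcal E)/p)=M[1/d].
\]
The fiber of the canonical map is $\Sigma THH(\mathcal E)_{hS^1}$. It is $K(1)$-acyclic because $THH(\mathcal E)$ is a $\Z$-module. So $\EE(\C)/p$ is the fiber of $\varphi-1$ on $L_{K(1)}TP(\mathcal E)/p$.

For a Frobenius-semilinear endomorphism $\varphi$ of a finite dimensional vector space over an algebraically closed field, $\varphi-1$ is onto with finite kernel. Thus $\EE(\C)/p$ has finite homotopy groups. It follows that the groups $\pi_i\EE(\C)$ are finitely generated over $\Z_p$, and so $\EE(\C)$ is perfect over $\KK\simeq KU_p$.
\end{proof}

\end{document}
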